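\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{Absolutely continuous spectrum from a single point at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J50, 35P25, 22E40}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We study the spectral type of the Laplacian on a manifold of dimension $n+1$ which is conformally compact near one point at infinity and arbitrary elsewhere. If the curvature tends to $-\kappa^2$ at that point, we show that the spectrum above $n^2\kappa^2/4$ is purely absolutely continuous, with infinite multiplicity. The absence of eigenvalues there goes back to Mazzeo, but singular continuous spectrum had been excluded only under hypotheses on the whole of infinity. It follows that no conformally compact manifold has singular continuous spectrum, even when its curvature at infinity varies. It also follows that the spectrum above $n^2/4$ is purely absolutely continuous for every Kleinian group of the second kind, finitely generated or not. The proof localizes a positive commutator estimate along a manifold of radial points, in the manner of Haber and Vasy, and carries it down to the threshold weight. We then prove an analogue for locally symmetric spaces of arbitrary rank, where only the absence of principal eigenvalues was known.
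\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The subject of this paper is the spectral type of the Laplacian on a Riemannian manifold of dimension $n+1$ which is conformally compact near one point $q$ at infinity. If the sectional curvatures tend to $-\kappa^2$ at $q$, then waves of energy above $n^2\kappa^2/4$ can escape near $q$, and the local uniqueness theorem of Mazzeo \cite{Maz91} shows that no such energy is an eigenvalue. That theorem says nothing about singular continuous spectrum. The usual ways of excluding it, through a parametrix \cite{MM,Bor,GM} or a limiting absorption principle \cite{Kum,IS}, require control of the whole of infinity. By adapting the way Haber and Vasy \cite{HV} localize a positive commutator estimate along a manifold of radial points, we show that the one point $q$ is enough.

This answers the question of spectral type in two classical settings where, to our knowledge, it was open. The first is that of conformally compact metrics with variable curvature at infinity. Borthwick \cite{Bor} constructed the limiting resolvent at generic energies, and we rule out singular continuous spectrum at the remaining ones. The second is that of Kleinian groups of the second kind, where absolute continuity was known for geometrically finite groups \cite{Pat,LP,GM}. We need no finiteness assumption.

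Lastly, we treat locally symmetric spaces $\Gamma\backslash G/K$ of any rank. Weich and Wolf \cite{WW} proved that the invariant differential operators have no principal joint eigenvalues if $\Gamma$ has a wandering point in the visual boundary. Under this hypothesis we determine the principal part of the joint spectrum completely: it is unitarily equivalent to the spectrum of $G/K$ itself.

The hypotheses in all of these results are local at infinity. The rest of the manifold may be incomplete, may have infinitely many ends, and may trap geodesics in any way. In this generality we do not prove a limiting absorption principle, and our argument does not pass through one.

In Section~\ref{sect:setup} we fix terminology, and in Section~\ref{sect:known} we recall what is known. Section~\ref{sect:radial} describes the radial points. The theorems are stated in Section~\ref{sect:statements} and their proofs are sketched in Section~\ref{sect:sketch}. In Section~\ref{sect:prelim} we choose coordinates and attach generalized eigenfunctions to singular spectrum. In Section~\ref{sect:commutator} we exclude singular spectrum, assuming two lemmas, which we prove in Section~\ref{sect:estimates}. Section~\ref{sect:mult} computes the multiplicity. Section~\ref{sect:rank} contains the statement and proof of the theorem in higher rank.

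\subsection{Basic Setup}\label{sect:setup}

Let $(M,g)$ be a connected smooth Riemannian manifold without boundary, of dimension $n+1\geq2$ and not necessarily complete. Let $\Delta\geq0$ be its Laplacian and let $V\in C^\infty(M;\RR)$. We denote by $H$ any self-adjoint extension of $\Delta+V$ from $C_c^\infty(M)$, and by $E$ the spectral measure of $H$. In particular $H$ may be the Dirichlet or Neumann operator on a domain in a larger manifold.

We say that $H$ has \emph{Lebesgue spectrum} on an interval $I$ if its part in $E(I)L^2(M)$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(I_\lambda;\ell^2)$. This means that the spectrum in $I$ is purely absolutely continuous and has infinite multiplicity almost everywhere.

\begin{define}\label{def:patch}
A \emph{patch at infinity} is a chart which identifies an open subset of $M$ with $O\cap\{x>0\}$, where $O$ is open in $\RR_x\times\RR^n_y$, and in which $x^2g$ and $V$ extend smoothly to $O\cap\{x\geq0\}$, the former as a Riemannian metric. The points of $O\cap\{x=0\}$ are \emph{points at infinity}. At such a point $q$ we set
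\[
\kappa(q)=|dx|_{x^2g}(q),\qquad \lambda_0(q)=\frac{n^2\kappa(q)^2}{4}+V(q).
\]
\end{define}

The sectional curvatures tend to $-\kappa(q)^2$ at $q$. The manifold is \emph{conformally compact} if it is the interior of a compact manifold with non-empty boundary and every boundary point is a point at infinity in this sense.

\subsection{Standard Results on the Spectrum}\label{sect:known}

\begin{thm}[Mazzeo \cite{Maz88,Maz91}]\label{thm:mazzeo}
Let $(M,g)$ be conformally compact, and let $\kappa_0$ be the minimum of $\kappa$. The essential spectrum of $\Delta$ is $[n^2\kappa_0^2/4,\infty)$, and its interior contains no eigenvalue. \qed
\end{thm}

When $\kappa$ is constant, the meromorphic continuation of the resolvent \cite{MM} excludes singular continuous spectrum. When $\kappa$ varies, every value of $\lambda_0$ is a threshold for some direction of escape. The construction in \cite{Bor} applies at energies which are not critical values of $\lambda_0$. The critical values form a compact null set, but this set can be uncountable, and so could carry singular continuous spectrum. For high energies see \cite{SW}.

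\subsection{The radial point picture}\label{sect:radial}

This section explains the connection with \cite{HV} and is not needed for the proofs. Put $r=-\log x$. Near $q$ the operator $H-\lambda$ is equivalent to one with leading symbol $\xi^2+|\eta|^2-\nu(y)^2$. Here $\xi$ and $\eta$ are the symbols of $D_r$ and $xD_y$, and $\nu^2=(\lambda-\lambda_0)/\kappa^2$. To leading order the Hamilton equations are
\[
\dot x=-2\xi x,\qquad \dot\eta=-2\xi\eta+O(x),\qquad \dot\xi=2|\eta|^2+O(x),\qquad \dot y=O(x|\eta|).
\]
The sets $\{x=0,\ \eta=0,\ \xi=\pm\nu(y)\}$ are therefore manifolds of sinks and of sources, parametrized by $y$, and $\dot y$ vanishes on them to second order. This is the structure which Haber and Vasy isolate at a Lagrangian submanifold of radial points. Their idea is that it lets one localize the radial point estimates of Melrose and Vasy \cite{Mel,Vasy} to a single value of $y$, because the derivative of a cutoff in $y$ can be dominated by the contraction in the normal variables.

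\subsection{Statement of Theorems}\label{sect:statements}

We begin with the two special cases mentioned above.

\begin{thm}\label{thm:special}
Let $V=0$.
\begin{itemize}
\item If $(M,g)$ is conformally compact, then $\Delta$ has no singular continuous spectrum, and it has Lebesgue spectrum on $(n^2\kappa_0^2/4,\infty)$.
\item If $M=\Gamma\backslash\mathbb H^{n+1}$, where $\Gamma$ is any torsion-free discrete group of isometries whose limit set is not the whole sphere, then $\Delta$ has Lebesgue spectrum on $(n^2/4,\infty)$.
\end{itemize}
\end{thm}

The second case includes infinitely generated groups, as well as hyperbolic $3$-manifolds with one degenerate and one flaring end. The general statement is as follows.

\begin{thm}\label{thm:general}
If $(M,g,V)$ has a point at infinity $q$, then $H$ has Lebesgue spectrum on $(\lambda_0(q),\infty)$.
\end{thm}

For the first part of Theorem~\ref{thm:special}, take $q$ with $\kappa(q)=\kappa_0$ and use Theorem~\ref{thm:mazzeo} below the threshold. For the second, note that a small half-ball centred in the domain of discontinuity projects injectively to $M$. Theorem~\ref{thm:general} also applies to a smooth potential on $\mathbb H^{n+1}$ which vanishes on one half-space and is arbitrary, for instance random, outside it.

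The theorem in higher rank needs more notation, and we state it as Theorem~\ref{thm:rank}.

\subsection{Sketch of Proofs}\label{sect:sketch}

Let $\psi$ have singular spectral measure $\mu$, and put $I_\epsilon=[\lambda-\epsilon,\lambda+\epsilon]$. For $\mu$-almost every $\lambda$, the functions $u_\epsilon=E(I_\epsilon)\psi/\mu(I_\epsilon)$ converge locally to a nonzero solution $u$ of $(\Delta+V-\lambda)u=0$. Singularity of $\mu$ gives
\begin{equation}\label{eq:virial}
\|u_\epsilon\|\,\|(H-\lambda)u_\epsilon\|\leq\epsilon/\mu(I_\epsilon)\longrightarrow0.
\end{equation}
Hence $\langle[H,A]u_\epsilon,u_\epsilon\rangle\to0$ for a commutant $A$ with bounded coefficients, just as if $u$ were an $L^2$ eigenfunction. The principle that singular spectrum forces generalized eigenfunctions to be small is familiar from subordinacy theory; see Kiselev and Last \cite{KL} for a multidimensional form.

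Our commutant is $\chi(y)^{2N}(x+\delta)^{-1}\partial_r$. As in \cite{HV}, it is the product of a cutoff along the radial set and a regularized weight. In \cite{HV} the regularized weight stays strictly above the threshold order. Here it must come down exactly to the threshold, so that \eqref{eq:virial} applies. We also have no a priori control of $u_\epsilon$ where $d\chi\neq0$, beyond a bound with a large power of $x$. The power $2N$ deals with this. Where $\chi^2\geq x$, the term containing $d\chi$ is absorbed by the positive terms, and where $\chi^2<x$ it is $O(x^N)$.

Letting $\epsilon\to0$ and then $\delta\to0$ shows that $x^{-1/2}u$ is in $L^2$ near $q$. The same estimate can then be iterated, so $u$ vanishes to infinite order near $q$. A Carleman estimate, localized by replacing $x$ with $x/(1-|y|^2)$, gives $u=0$, which is a contradiction.

\section{Coordinates and Generalized Eigenfunctions}\label{sect:prelim}

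\subsection{Choice of coordinates}

\begin{lem}\label{lem:coordinates}
Near a point at infinity $q$ there are coordinates $(x,y)$, centred at $q$, in which
\[
g=\frac{dx^2+h}{a^2x^2}.
\]
Here $h=h_{ij}(x,y)dy^idy^j$ and $a>0$ are smooth up to $x=0$, and $a(0,y)=\kappa(y)$. Put $r=-\log x$ and $m=x^{n/2}a^{(n-1)/2}(\det h)^{-1/4}$. If $u=mv$ and $\lambda\in\RR$, then
\begin{equation}\label{eq:conj}
|u|^2\,d\vol_g=a^{-2}|v|^2\,dr\,dy,\qquad (\Delta+V-\lambda)u=a^2m\,Pv,
\end{equation}
where
\[
P=-\partial_r^2-x^2\partial_ih^{ij}\partial_j-\nu(y)^2+xb,\qquad \nu^2=\frac{\lambda-\lambda_0}{\kappa^2},
\]
and $b$ is real and smooth up to $x=0$.
\end{lem}

\begin{proof}
Let $\tilde x$ be the first coordinate of the patch, and take boundary normal coordinates for $\tilde x^2g$. Then $\tilde x^2g=dx^2+h$ and $\tilde x=ax$, with $a=\kappa$ at $x=0$. Put $\omega=(ax)^{1-n}(\det h)^{1/2}$ and $L=\partial_x^2+\partial_ih^{ij}\partial_j$. We have
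\[
\Delta=-(ax)^2\omega^{-1}\bigl(\partial_x\omega\partial_x+\partial_i\omega h^{ij}\partial_j\bigr),\qquad
\omega^{1/2}\Delta\omega^{-1/2}=(ax)^2\bigl(-L+\omega^{-1/2}L(\omega^{1/2})\bigr).
\]
The function $x^2\omega^{-1/2}L(\omega^{1/2})$ is smooth and equals $(n^2-1)/4$ at $x=0$. Since $m=(x/\omega)^{1/2}$ and $x^{3/2}\partial_x^2x^{1/2}=\partial_r^2-\frac14$, the second identity in \eqref{eq:conj} follows. The first follows from $d\vol_g=(ax)^{-n-1}(\det h)^{1/2}dx\,dy$.
\end{proof}

After dilating $y$, we may assume that the coordinates are valid near the set $\{0\leq x\leq3x_0,\ |y|\leq3\}$, and that this set lies in any prescribed neighborhood of $q$. For $0<t\leq3$ let
\[
\Omega_t=\{0<x<tx_0,\ |y|<t\},
\]
and write $\|\cdot\|_t$ for the norm of $L^2(\Omega_t,dr\,dy)$. For $\tau\geq0$ let
\[
P_\tau=x^{-\tau}Px^\tau=P+2\tau\partial_r-\tau^2 .
\]
The geometry is uniformly bounded on small balls of fixed radius centred in $\Omega_3$. Summing interior elliptic estimates over such balls gives, for $s\in\RR$ and $t_1<t_2\leq3$,
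\begin{equation}\label{eq:elliptic}
\|x^s\partial_rz\|_{t_1}+\|x^{s+1}\partial_yz\|_{t_1}\leq C\bigl(\|x^sz\|_{t_2}+\|x^sP_\tau z\|_{t_2}\bigr).
\end{equation}

\subsection{Spectral Lemma}

The following is a form of the Gelfand--Kostyuchenko expansion; compare \cite{Ber}.

\begin{lem}\label{lem:kernel}
Let $E$ be a projection-valued measure on a compact set $B_0\subset\RR^k$, acting on a separable Hilbert space $\mathcal H$. Let $\iota:\mathcal H\to\cK$ be an injective Hilbert--Schmidt operator. Let $\psi\in\mathcal H$ and $\mu=\|E(\cdot)\psi\|^2$. Then there is a function $\lambda\mapsto u_\lambda$ in $L^2(\mu;\cK)$, nonzero $\mu$-almost everywhere, such that
\[
\iota\Bigl(\int f\,dE\Bigr)\psi=\int f(\lambda)u_\lambda\,d\mu(\lambda)\qquad\text{for all }f\in L^2(\mu).
\]
\end{lem}

\begin{proof}
The map $f\mapsto(\int f\,dE)\psi$ is an isometry from $L^2(\mu)$ to $\mathcal H$. Its composition with $\iota$ is Hilbert--Schmidt, and so has a kernel in $L^2(\mu;\cK)$. If the kernel vanishes on a set $B$, then $\iota E(B)\psi=0$, so $\mu(B)=0$.
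\end{proof}

\begin{cor}\label{cor:approx}
Let $B_0\subset\RR$ be a compact set of Lebesgue measure zero with $E(B_0)\neq0$. Then there are $\lambda\in B_0$, a nonzero smooth solution $u$ of $(\Delta+V-\lambda)u=0$ on $M$, and smooth functions $u_\epsilon$ in the domain of $H$ such that, as $\epsilon\to0$,
\begin{enumerate}
\item $u_\epsilon\to u$ in $L^2_{\mathrm{loc}}(M)$, and $x^nu_\epsilon\to x^nu$ in $L^2(\Omega_3,d\vol_g)$;
\item $\|(H-\lambda)u_\epsilon\|\to0$ and $\|u_\epsilon\|\,\|(H-\lambda)u_\epsilon\|\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\mathcal H=E(B_0)L^2(M)$. If $\phi\in\mathcal H$, then $\|(\Delta+V)^j\phi\|\leq C^j\|\phi\|$ for all $j$. By elliptic regularity $\phi$ is smooth and $|\phi(p)|\leq c(p)\|\phi\|$, where $c$ is locally bounded on $M$ and bounded on $\Omega_3$. Choose a continuous $w_1>0$ with $cw_1\in L^2(M)$, and set $w=w_1+x^n1_{\Omega_3}$. Then $cw\in L^2(M)$. An orthonormal basis of $\mathcal H$ satisfies $\sum_j|\phi_j(p)|^2\leq c(p)^2$, so the inclusion of $\mathcal H$ in $\cK=L^2(M,w^2d\vol_g)$ is Hilbert--Schmidt.

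Apply Lemma~\ref{lem:kernel} to some nonzero $\psi\in\mathcal H$. The measure $\mu$ is singular. By the differentiation theorems for Radon measures \cite[Chapter 2]{Mat}, $\mu$-almost every $\lambda$ is a Lebesgue point of $\lambda\mapsto u_\lambda$ and satisfies $\epsilon/\mu(I_\epsilon)\to0$, where $I_\epsilon=[\lambda-\epsilon,\lambda+\epsilon]$. Fix such a $\lambda$ with $u:=u_\lambda\neq0$, and put $u_\epsilon=E(I_\epsilon)\psi/\mu(I_\epsilon)$. Then $u_\epsilon\to u$ in $\cK$, which gives (1). Also $\|u_\epsilon\|^2=1/\mu(I_\epsilon)$ and $\|(H-\lambda)u_\epsilon\|\leq\epsilon\|u_\epsilon\|$, which gives (2). The equation for $u$ follows in the limit.
\end{proof}

\section{Commutator Argument}\label{sect:commutator}

We state the two lemmas on which the argument rests, and use them to exclude singular spectrum. They are proved in Section~\ref{sect:estimates}.

\begin{lem}\label{lem:radial}
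Suppose that $\lambda>\lambda_0(y)$ for $|y|\leq3$. Let $\tau,s\geq0$ and $0<t_1<t_2\leq3$. There are $C,\delta_0>0$ such that the following holds. If $0<\delta\leq\delta_0$, and $z$ is smooth on $\Omega_{t_2}$ with $z$ and $F=P_\tau z$ in $L^2(\Omega_{t_2})$, then
\begin{equation}\label{eq:radial}
\Bigl\|\frac{x^{1/2}}{x+\delta}\,z\Bigr\|_{t_1}^2\leq\frac C\delta\,\|F\|_{t_2}\bigl(\|z\|_{t_2}+\|F\|_{t_2}\bigr)+C\bigl(\|x^sz\|_{t_2}^2+\|x^sF\|_{t_2}^2\bigr).
\end{equation}
\end{lem}

The point is that $s$ may be arbitrarily large, so the last term needs only very weak a priori information.

\begin{lem}\label{lem:uc}
If $(\Delta+V-\lambda)u=0$ on $M$ and $x^{-j}u\in L^2(\Omega_{3/2},d\vol_g)$ for every $j$, then $u=0$.
\end{lem}

\begin{rmk}
Lemma~\ref{lem:uc} is essentially Mazzeo's theorem \cite{Maz91}. We include a proof of the form we use.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:general}, absence of singular spectrum]
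Suppose that $H$ has singular spectrum in $(\lambda_0(q),\infty)$. By inner regularity this interval contains a compact null set $B_0$ with $E(B_0)\neq0$. Choose the coordinates so that $\lambda_0(y)<\min B_0$ for $|y|\leq3$. Take $\lambda$, $u$ and $u_\epsilon$ from Corollary~\ref{cor:approx}, and write $u=mv$ and $u_\epsilon=mv_\epsilon$.

We apply Lemma~\ref{lem:radial} to $v_\epsilon$, with $\tau=0$, $s=n$, $t_1=2$ and $t_2=3$. Keep $\delta$ fixed and let $\epsilon\to0$. By \eqref{eq:conj} and Corollary~\ref{cor:approx}, every term containing $F=Pv_\epsilon$ tends to zero, and
\[
\Bigl\|\frac{x^{1/2}}{x+\delta}\,v\Bigr\|_2^2\leq C\|x^nv\|_3^2<\infty .
\]
As $C$ is independent of $\delta$, monotone convergence gives $x^{-1/2}v\in L^2(\Omega_2)$.

Now set $t(j)=\frac32+\frac1{2j}$, and suppose that $z=x^{-j/2}v\in L^2(\Omega_{t(j)})$. Since $P_{j/2}z=0$, we may apply Lemma~\ref{lem:radial} with $\tau=j/2$ and $s=0$. Letting $\delta\to0$ gives $x^{-(j+1)/2}v\in L^2(\Omega_{t(j+1)})$. By induction the hypothesis of Lemma~\ref{lem:uc} holds. Thus $u=0$, a contradiction.
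\end{proof}

\section{Proof of the Estimates}\label{sect:estimates}

\subsection{Proof of Lemma~\ref{lem:radial}}

We write the commutator as the derivative of an energy function, as in \cite{Kato,CV}. Fix $t'\in(t_1,t_2)$ and an integer $N\geq\max(1,2s)$. Let $\chi\in C_c^\infty(\{|y|<t'\};[0,1])$ equal $1$ for $|y|\leq t_1$, and put $\zeta=\chi^{2N}$. For $x<t'x_0$ define
\begin{align*}
S(r)&=\int\zeta\bigl(|\partial_rz|^2+(\nu^2+\tau^2)|z|^2\bigr)\,dy,\\
T(r)&=\int\zeta\,x^2h^{ij}\partial_iz\,\partial_j\bar z\,dy,
\end{align*}
and $\cE=S-T$. These functions are smooth, and by \eqref{eq:elliptic} they are integrable in $r$. The equation for $z$ reads
\[
\partial_r^2z+(\nu^2+\tau^2)z=2\tau\partial_rz-x^2\partial_i(h^{ij}\partial_jz)+xbz-F.
\]
Using $\partial_r=-x\partial_x$ and integrating by parts in $y$, we obtain
\begin{align}
\cE'={}&2T+4\tau\int\zeta|\partial_rz|^2\,dy+\int\zeta x^3(\partial_xh^{ij})\partial_iz\,\partial_j\bar z\,dy\notag\\
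&+2\Re\int x^2h^{ij}(\partial_i\zeta)\,\partial_jz\,\partial_r\bar z\,dy+2\Re\int\zeta(xbz-F)\,\partial_r\bar z\,dy.\label{eq:identity}
\end{align}

The second term on the right is nonnegative. The third term and the term containing $b$ are at most $Cx(S+T)$ in absolute value, because $\nu^2$ has a positive lower bound. Since $|d\zeta|\leq C\chi^{2N-1}$, the term coming from the cutoff is at most
\[
\tfrac12T+C\int_{|y|<t'}x^2\chi^{2N-2}|\partial_rz|^2\,dy
\]
in absolute value. Considering the cases $\chi^2\geq x$ and $\chi^2<x$ separately, we see that
\[
x^2\chi^{2N-2}\leq x\chi^{2N}+x^{N+1}.
\]
Therefore there is a constant $C_1$ such that
\begin{equation}\label{eq:energy}
\cE'\geq\tfrac32T-C_1x(S+T)-e,
\end{equation}
where
\[
e(r)=C_1\int_{|y|<t'}\bigl(x^{N+1}|\partial_rz|^2+|F|\,|\partial_rz|\bigr)\,dy.
\]

Let $w=(x+\delta)^{-1}$. Then $w'=xw^2$, so $0<w'\leq w$ and $xw=(x+\delta)w'$. Set $\delta_0=1/(8C_1)$, and fix $R$ with $e^{-R}<\min(\delta_0,t_1x_0)$. For $r\geq R$ and $\delta\leq\delta_0$, \eqref{eq:energy} gives
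\[
(w\cE)'\geq\bigl(1-C_1(x+\delta)\bigr)w'S+\bigl(\tfrac12-C_1x\bigr)wT-we\geq\tfrac12w'S-we.
\]
Let $\theta(r)$ be smooth and nondecreasing, equal to $0$ for $r\leq R$ and to $1$ for $r\geq R+1$. We multiply by $\theta$ and integrate. As $w\cE$ is integrable, it tends to zero along some sequence $r\to\infty$, so there is no contribution from infinity. Hence
\[
\tfrac12\int\theta w'S\,dr\leq\int\theta'w|\cE|\,dr+\int\theta we\,dr .
\]
On the support of $\theta'$ the weight $w$ is bounded independently of $\delta$. Everywhere we have $w\leq\delta^{-1}$ and $wx^{N+1}\leq x^N\leq Cx^{2s}$. The right side is thus at most
\[
C\bigl(\|x^sz\|_{t'}^2+\|x^s\partial_rz\|_{t'}^2+\|x^{s+1}\partial_yz\|_{t'}^2\bigr)+C\delta^{-1}\|F\|_{t'}\|\partial_rz\|_{t'},
\]
which \eqref{eq:elliptic} bounds by the right side of \eqref{eq:radial}. Since $w'=x(x+\delta)^{-2}$, this estimates the part of the left side of \eqref{eq:radial} where $r\geq R+1$. The remaining part is at most $C\|x^sz\|_{t_1}^2$. \qed

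\subsection{Proof of Lemma~\ref{lem:uc}}

We may assume that $u$ is real. In this proof, norms and covariant derivatives refer to the metric $g_0=a^2g=dr^2+e^{2r}h$, and $\mathcal L=\operatorname{div}\operatorname{grad}$ for $g_0$. On $\Omega_1$ we have
\begin{equation}\label{eq:ineq}
|\mathcal Lu|\leq C(|u|+|\nabla u|),
\end{equation}
and by \eqref{eq:elliptic}, $x^{-j}(|u|+|\nabla u|)\in L^2(\Omega_1)$ for every $j$.

Let $\sigma=r+\log(1-|y|^2)$ for $|y|<1$. The region $\{\sigma\geq\sigma_0\}$ lies in $\Omega_1$ when $\sigma_0$ is large, and its intersection with $\{r\leq R\}$ is compact. We have $\nabla^2r=g_0-dr^2+O(x)$. On this region the covariant derivatives of $\log(1-|y|^2)$ of orders one to four are $O(x/(1-|y|^2))=O(e^{-\sigma})$. We may therefore fix $\sigma_0$ so that, on $\{\sigma\geq\sigma_0\}$, the functions $\mathcal L\sigma$ and $\mathcal L^2\sigma$ are bounded and
\[
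\bigl||\nabla\sigma|^2-1\bigr|\leq\tfrac1{10},\qquad
|\nabla^2\sigma(\nabla\sigma,\nabla\sigma)|\leq\tfrac1{10},\qquad
\nabla^2\sigma\geq\tfrac9{10}g_0-d\sigma^2 .
\]

Write $e^{\tau\sigma}\mathcal Le^{-\tau\sigma}=\mathcal S+\mathcal A$, where
\[
\mathcal S=\mathcal L+\tau^2|\nabla\sigma|^2,\qquad \mathcal A=-2\tau\nabla\sigma\cdot\nabla-\tau\mathcal L\sigma.
\]
Let $z$ be real, smooth and compactly supported in $\{\sigma\geq\sigma_0\}$. Integration by parts gives
\[
2\langle\mathcal Sz,\mathcal Az\rangle=\int\Bigl(4\tau\nabla^2\sigma(\nabla z,\nabla z)+4\tau^3\nabla^2\sigma(\nabla\sigma,\nabla\sigma)z^2-\tau(\mathcal L^2\sigma)z^2\Bigr).
\]
From the definition of $\mathcal A$, and from pairing $\mathcal Sz$ with $z$, we also have
\[
\|\nabla\sigma\cdot\nabla z\|^2\leq\tfrac12\tau^{-2}\|\mathcal Az\|^2+C\|z\|^2,\qquad
\tfrac45\tau^2\|z\|^2\leq\|\nabla z\|^2+3\tau^{-2}\|\mathcal Sz\|^2.
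\]
Combining these,
\begin{align*}
\|(\mathcal S+\mathcal A)z\|^2\geq{}&(1-6\tau^{-1})\|\mathcal Sz\|^2+(1-2\tau^{-1})\|\mathcal Az\|^2\\
&+\tfrac85\tau\|\nabla z\|^2+\bigl(\tfrac65\tau^3-C\tau\bigr)\|z\|^2 .
\end{align*}
For large $\tau$, the function $f=e^{-\tau\sigma}z$ thus satisfies
\begin{equation}\label{eq:carleman}
\tau^3\|e^{\tau\sigma}f\|^2+\tau\|e^{\tau\sigma}\nabla f\|^2\leq C\|e^{\tau\sigma}\mathcal Lf\|^2 .
\end{equation}

Let $\theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply \eqref{eq:carleman} to $\theta(R-r)\theta(\sigma-\sigma_0)u$ and let $R\to\infty$. Since $\sigma\leq r$ and $u$ decays rapidly, \eqref{eq:carleman} holds for $f=\theta(\sigma-\sigma_0)u$. By \eqref{eq:ineq}, its right side is at most
\[
C\|e^{\tau\sigma}f\|^2+C\|e^{\tau\sigma}\nabla f\|^2+Ce^{2\tau(\sigma_0+1)}\int_{\Omega_1}\bigl(u^2+|\nabla u|^2\bigr).
\]
For large $\tau$ the first two terms are absorbed. Letting $\tau\to\infty$ shows that $u=0$ where $\sigma>\sigma_0+1$. As $M$ is connected, unique continuation \cite{Aro} gives $u=0$. \qed

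\section{Multiplicity}\label{sect:mult}

We finish the proof of Theorem~\ref{thm:general} by Cook's method. On $L^2(\RR_r\times\{|y|<1\})$ let
\[
H_0=-\kappa(y)^2\partial_r^2+\lambda_0(y).
\]
Let $\theta(r)$ be smooth, supported in $\{x<x_0\}$, and equal to $1$ for large $r$. Define $J\phi=ma\theta\phi$ on $\Omega_1$, extended by zero to $M$. By Lemma~\ref{lem:coordinates}, $\|J\phi\|=\|\theta\phi\|$, and $(\Delta+V)J-JH_0=ma\,Q$. Here $Q$ is a second order differential operator in $\partial_r,\partial_y$ whose coefficients are $O(x)$ and are supported in $\{x<x_0\}$.

Suppose that the Fourier transform of $\phi$ in $r$ belongs to $C_c^\infty((0,\infty)\times\{|y|<1\})$, and let $\phi_t=e^{-itH_0}\phi$. Then $J\phi_t$ is in the domain of $H$, since it is a limit in the graph norm of its truncations in $r$. The group velocity is bounded below on the support of the Fourier transform. By non-stationary phase there is $c>0$ such that $\phi_t$ and its derivatives are $O((t+|r|)^{-\infty})$ for $r\leq ct$. For $r\geq ct$ we have $x\leq e^{-ct}$, while the derivatives of $\phi_t$ of order at most two have $L^2$ norm $O(1+t^2)$. Consequently
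\[
\|(HJ-JH_0)\phi_t\|=O(t^{-\infty}),\qquad \|J\phi_t\|\to\|\phi\|\qquad(t\to+\infty).
\]
So $\lim e^{itH}Je^{-itH_0}$ exists strongly on the subspace of positive frequencies, and is an isometry intertwining $H_0$ with $H$. On this subspace $H_0$ is equivalent to multiplication by $\lambda$ on
\[
\int^\oplus L^2\bigl(\{|y|<1:\lambda_0(y)<\lambda\}\bigr)\,d\lambda .
\]
The fibres are infinite dimensional for $\lambda>\lambda_0(q)$. Together with Section~\ref{sect:commutator} and the separability of $L^2(M)$, this proves Theorem~\ref{thm:general}. \qed

\section{Higher Rank}\label{sect:rank}

We now prove the analogue for locally symmetric spaces. The localization is again to a neighborhood of one boundary point. As in \cite{WW}, convolution on the group provides regularity along the boundary, so that the expansions of van den Ban and Schlichtkrull apply. These take the place of Lemmas~\ref{lem:radial} and~\ref{lem:uc}.

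We use standard facts from \cite{Hel}. Let $G$ be a connected noncompact semisimple Lie group with finite centre, $K$ a maximal compact subgroup, $X=G/K$ and $o=eK$. Let $\fa$ be a Cartan subspace, of dimension $k$, with open Weyl chamber $\fa^+$, Weyl group $W$ and half-sum of positive roots $\rho$. From now on $g$ denotes an element of $G$. The Harish-Chandra isomorphism $D\mapsto p_D$ maps the algebra $\mathbb D(X)$ of invariant differential operators onto the $W$-invariant polynomials on $\fa^*_{\mathbb C}$. We normalize it so that $p_\Delta(\lambda)=|\rho|^2+|\lambda|^2$ for $\lambda\in\fa^*$. The formally symmetric operators are those for which $p_D$ is real on $\fa^*$.

Let $\Gamma\subset G$ be discrete and torsion-free. Then $\mathbb D(X)$ has a joint spectral measure $E$ on $\fa^*_{\mathbb C}/W$, acting on $L^2(\Gamma\backslash X)$, and $\int p_D\,dE$ extends $D$ from $C_c^\infty$. The \emph{principal part} of $L^2(\Gamma\backslash X)$ is the range of $E(\fa^*/W)$. We identify $\fa^*/W$ with the closed positive chamber in $\fa^*$. The principal part is the whole space when $L^2(\Gamma\backslash G)$ is tempered; see \cite{EO,LWW} for criteria.

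\begin{define}
A \emph{sector} is a set $\Sigma=U\exp(\cC)\,o$. Here $U\subset G$ is non-empty, open and relatively compact, $\cC=\{Z\in\cC_0:|Z|>R_0\}$ with $R_0>0$, and $\cC_0$ is a non-empty open cone with closure in $\fa^+\cup\{0\}$. The sector is \emph{wandering} if $\gamma\Sigma\cap\Sigma\neq\emptyset$ for only finitely many $\gamma\in\Gamma$.
\end{define}

Every neighborhood of a point of the visual boundary contains a sector. So does every neighborhood of a point of the Furstenberg boundary in the maximal Satake compactification. A wandering point of either kind therefore gives a wandering sector.

\begin{thm}\label{thm:rank}
If $\Gamma$ has a wandering sector, then there is a unitary map from the principal part of $L^2(\Gamma\backslash X)$ onto $L^2(X)$ which intertwines the joint spectral measures of $\mathbb D(X)$. In particular $E(B)=0$ for every Lebesgue null Borel set $B\subset\fa^*/W$.
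\end{thm}

\begin{rmk}
The case in which $B$ is a point is due to Weich and Wolf \cite{WW}. They also allow wandering points in the other strata of the Satake boundary, and for those Theorem~\ref{thm:rank} is false. Indeed, if $G=G_1\times G_2$ and $\Gamma$ is a cocompact lattice in $G_1$, the principal spectrum is carried by countably many proper affine subspaces. We make no assertion about the non-principal spectrum.
\end{rmk}

The next lemma supplies examples.

\begin{lem}\label{lem:examples}
Let $G\subset SL(d,\RR)$ be stable under transposition, with $K=G\cap SO(d)$. Let $v$ be a unit vector with $e^Zv=\|e^Z\|v$ for $Z\in\fa^+$. Suppose that, for some $g_0\in G$, no matrix in the closure of $\{\gamma/\|\gamma\|:\gamma\in\Gamma\}$ annihilates $g_0v$. Then $\Gamma$ has a wandering sector.
\end{lem}

\begin{proof}
By compactness, $\|\gamma gv\|\geq c\|\gamma\|$ for all $\gamma\in\Gamma$ and all $g$ in a relatively compact neighborhood $U$ of $g_0$. Suppose that $\gamma ge^Zo=g'e^{Z'}o$, with $g,g'\in U$ and $Z,Z'\in\fa^+$. Then
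\[
c\|\gamma\|\,\|e^Z\|\leq\|\gamma ge^Z\|=\|g'e^{Z'}\|\leq C\|e^{Z'}\|.
\]
The same holds for $\gamma^{-1}$ with $Z$ and $Z'$ exchanged. Hence $\|\gamma\|\,\|\gamma^{-1}\|\leq(C/c)^2$, which leaves finitely many $\gamma$.
\end{proof}

This applies to every $\Gamma\subset SL(d,\RR)$ which preserves an open convex cone whose closure contains no line, with $g_0v$ in the cone. It also applies to every Kleinian group of the second kind in $SO_0(n,1)$, $n\geq3$, viewed in $SO_0(n,2)$. There one takes $g_0v$ proportional to $(v_0,1)$, where $v_0$ is the unit normal to a hyperplane of $\mathbb H^n$ whose boundary avoids the limit set. No bound on the growth of $\Gamma$ is needed. This matters, since for groups of small growth one could instead sum the spectral density of $X$ over $\Gamma$.

We use the following published results. Part (1) is the leading order of the expansion in \cite{BS87}, and part (2) is the local uniqueness theorem of \cite{BS89}.

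\begin{thm}[van den Ban--Schlichtkrull]\label{thm:BS}
Let $\lambda\in\fa^*$, and let $u\in C^\infty(X)$ satisfy $Du=p_D(\lambda)u$ for all $D\in\mathbb D(X)$. Suppose that, for some $N$, every left derivative of $u$ by an element of $U(\mathfrak g)$ is $O(e^{Nd(o,\cdot)})$.
\begin{enumerate}
\item There are polynomials $Z\mapsto c_\eta(g,Z)$, for $\eta\in W\lambda$, depending smoothly on $g\in G$, such that
\[
e^{\rho(Z)}u(ge^Zo)-\sum_{\eta\in W\lambda}c_\eta(g,Z)e^{i\eta(Z)}\longrightarrow0
\]
as $Z\to\infty$ in any closed subcone of $\fa^+\cup\{0\}$.
\item If every $c_\eta(g,\cdot)$ vanishes for all $g$ in a non-empty open subset of $G$, then $u=0$. \qed
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\Sigma=U\exp(\cC)o$ be a wandering sector. We first show that $E(B_0)=0$ for every compact null set $B_0$ in the closed chamber of $\fa^*$. Suppose otherwise. Let $\psi\neq0$ lie in $\mathcal H=E(B_0)L^2(\Gamma\backslash X)$, and write $\psi_B=E(B)\psi$ and $\mu(B)=\|\psi_B\|^2$. We identify functions on $\Gamma\backslash X$ with their lifts to $X$.

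\emph{Step 1: generalized eigenfunctions.} The number of $\gamma\in\Gamma$ with $d(\gamma p,p)\leq2$ is at most $Ce^{Cd(o,p)}$, because each such $\gamma$ moves $o$ by at most $2+2d(o,p)$. Elliptic regularity on the unit ball about $p$ then gives $|\phi(p)|\leq Ce^{Cd(o,p)}\|\phi\|$ for $\phi\in\mathcal H$. As in Corollary~\ref{cor:approx}, the lift from $\mathcal H$ to $\cK=L^2(X,e^{-Nd(o,\cdot)}d\vol)$ is Hilbert--Schmidt for large $N$.

Lemma~\ref{lem:kernel} gives $u_\lambda\in\cK$, nonzero almost everywhere, with $\psi_B=\int_Bu_\lambda\,d\mu$. It also gives $\int_B(D-p_D(\lambda))u_\lambda\,d\mu=0$ as a distribution, for every $B$ and $D$. Hence almost every $u_\lambda$ is a joint eigenfunction. By elliptic regularity it is smooth and satisfies $|u_\lambda|\leq Ce^{Nd(o,\cdot)}\|u_\lambda\|_{\cK}$. For $\varphi\in C_c^\infty(G)$, the function
\[
u_\lambda^\varphi(p)=\int_G\varphi(g)u_\lambda(gp)\,dg
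\]
therefore satisfies the hypotheses of Theorem~\ref{thm:BS}.

\emph{Step 2: an estimate in the sector.} Fix $\varphi$ and $g_1\in G$ with $(\operatorname{supp}\varphi)g_1\subset U$, and let
\[
f_\lambda(Z)=e^{\rho(Z)}u_\lambda^\varphi(g_1e^Zo).
\]
We claim that, for every Borel set $B$,
\begin{equation}\label{eq:sector}
\int_{\cC}\Bigl|\int_Bf_\lambda(Z)\,d\mu(\lambda)\Bigr|^2dZ\leq C\mu(B).
\end{equation}
Put $\Phi=1_\Sigma|\psi_B|^2$. By the Cauchy--Schwarz inequality, the left side is at most
\[
C\int_U\int_{\cC}\Phi(ge^Zo)e^{2\rho(Z)}dZ\,dg\leq C\int_{UK}\int_K\int_{\cC}\Phi(gle^Zo)e^{2\rho(Z)}dZ\,dl\,dg .
\]
On $\cC$ the volume density in polar coordinates is comparable to $e^{2\rho}$. The last integral is thus at most $C\int_X\Phi\,d\vol$. This is at most $C\|\psi_B\|^2$, since $\Sigma$ is wandering.

\emph{Step 3: the leading coefficients vanish.} Let $c_\eta^\lambda(Z)$, $\eta\in W\lambda$, be the polynomials of Theorem~\ref{thm:BS} for $u_\lambda^\varphi$ at $g_1$. We show that they vanish for almost every $\lambda$. For an integer $j\geq0$, $\beta\in C_c^\infty(\cC_0)$, $\eta\in\fa^*$ and large integers $R$, set
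\[
I_R(\lambda,\eta)=R^{-k-j}\int\beta(Z/R)e^{-i\eta(Z)}f_\lambda(Z)\,dZ .
\]
Suppose that the $c^\lambda_\eta$ are not all zero, and let $j$ be the largest of their degrees. Then
\begin{equation}\label{eq:growth}
|f_\lambda(Z)|\leq A(1+|Z|)^j\qquad(Z\in\cC)
\end{equation}
for some integer $A$. By the Riemann--Lebesgue lemma, for $w\in W$ the numbers $I_R(\lambda,w\lambda)$ converge as $R\to\infty$ to the integral of $\beta$ against the homogeneous part of degree $j$ of $c^\lambda_{w\lambda}$. So we can choose $w$, and $\beta$ from a fixed countable dense set, such that
\begin{equation}\label{eq:limit}
\lim_{R\to\infty}\Re I_R(\lambda,w\lambda)\geq1 .
\end{equation}

For fixed $j,A,w,\beta$, conditions \eqref{eq:growth} and \eqref{eq:limit} define a Borel set of $\lambda$. If the claim of this step fails, one of these countably many sets contains a compact set $B\subset B_0$ with $\mu(B)>0$. For $\lambda\in B$, \eqref{eq:growth} gives
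\[
|I_R(\lambda,\eta)|\leq C,\qquad |I_R(\lambda,\eta)-I_R(\lambda,\eta')|\leq CR|\eta-\eta'| .
\]
Fix $\delta>0$, and divide $\fa^*$ into cubes $Q$ of side $\delta/R$, with centres $\lambda_Q$. Since $B$ is compact and has Lebesgue measure zero, the number $N_R$ of cubes meeting it is $o(R^k)$. By \eqref{eq:sector} and the Cauchy--Schwarz inequality,
\[
\Bigl|\int_{B\cap Q}I_R(\lambda,w\lambda_Q)\,d\mu\Bigr|\leq CR^{-k/2}\mu(B\cap Q)^{1/2}.
\]
Replacing $\lambda_Q$ by $\lambda$ costs at most $C\delta\mu(B\cap Q)$. Summing over the cubes, we find
\[
\Bigl|\int_BI_R(\lambda,w\lambda)\,d\mu\Bigr|\leq C\bigl(N_RR^{-k}\bigr)^{1/2}\mu(B)^{1/2}+C\delta\mu(B).
\]
Let $R\to\infty$. By \eqref{eq:limit} and dominated convergence, $\mu(B)\leq C\delta\mu(B)$. As $C$ does not depend on $\delta$, this is a contradiction.

\emph{Step 4: absence of singular spectrum.} Choose non-empty open sets $U_1\ni e$ and $U_2$ with $U_1U_2\subset U$. Apply Step 3 with $\varphi$ running through a sequence of approximate identities in $U_1$, and with $g_1$ running through a countable dense subset of $U_2$. For almost every $\lambda$, and for each of these $\varphi$, the coefficients of $u_\lambda^\varphi$ then vanish on $U_2$ by continuity. Theorem~\ref{thm:BS}(2) gives $u_\lambda^\varphi=0$, and hence $u_\lambda=0$. This contradicts Step 1. By inner regularity, $E$ vanishes on all null sets in $\fa^*/W$.

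\emph{Step 5: multiplicity.} We first shrink $\Sigma$ so that it projects injectively. The group $G$ acts on the Furstenberg boundary with compact kernel, so the fixed set of each $\gamma\neq e$ is a proper analytic subset. Choose $g_0\in U$ whose image in that boundary is moved by each of the finitely many $\gamma\neq e$ with $\gamma\Sigma\cap\Sigma\neq\emptyset$. As $g\to g_0$ and $Z\to\infty$ in $\cC$, the points $ge^Zo$ accumulate only in the open chamber at infinity determined by $g_0$. Distinct open chambers are disjoint. It therefore suffices to shrink $U$ about $g_0$ and increase $R_0$.

Let $\bar N$ be the nilpotent subgroup belonging to the negative roots, and use the coordinates $(\bar n,Z)\mapsto g_0\bar ne^Zo$. Multiplication by $e^{-\rho(Z)}$ is unitary from $L^2(\bar N\times\fa)$ to $L^2(X)$, for a suitable Haar measure. Under this map $D\in\mathbb D(X)$ becomes
\begin{equation}\label{eq:horo}
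p_D(-i\partial_Z)+\sum_le^{-\alpha_l(Z)}Q_l .
\end{equation}
The sum is finite, each $\alpha_l$ is a nonzero sum of positive roots, and each $Q_l$ is a left-invariant differential operator on the direct product $\bar N\times\fa$.

Choose a non-empty open set $O\subset\bar N$ with $g_0O\subset U$, and a point $Z_0\in\cC_0$. Let $\theta(Z)$ be supported in $\cC$, with bounded derivatives of all orders, and equal to $1$ for large $Z$ in a conic neighborhood of $Z_0$. Define $J:L^2(O\times\fa)\to L^2(\Gamma\backslash X)$ by $J\phi=e^{-\rho}\theta\phi$, extended by zero.

Let $\lambda_1$ lie in the open chamber of $\fa^*$. The differentials of the real invariant polynomials at $\lambda_1$ span $\fa$, so there is a formally symmetric $D$ with $dp_D(\lambda_1)=Z_0$. Let $\mathcal V$ be a small ball about $\lambda_1$, and suppose that the Fourier transform of $\phi$ in $Z$ lies in $C_c^\infty(O\times\mathcal V)$. By non-stationary phase, $\phi_t=e^{-itp_D(-i\partial_Z)}\phi$ is rapidly decreasing, with its derivatives, outside the set where $Z/t$ is close to $Z_0$. Hence \eqref{eq:horo} gives, for every $D'\in\mathbb D(X)$ and as $t\to+\infty$,
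\[
\bigl\|\bigl(D'J-Jp_{D'}(-i\partial_Z)\bigr)\phi_t\bigr\|=O(t^{-\infty}),\qquad\|J\phi_t\|\to\|\phi\| .
\]
Taking $D'=D$ shows that $\mathcal W\phi=\lim e^{itD}J\phi_t$ exists and defines an isometry. For every formally symmetric $D'$, closedness of $\int p_{D'}dE$ then gives $D'\mathcal W=\mathcal Wp_{D'}(-i\partial_Z)$. Thus $\mathcal W$ intertwines the spectral measures, and the restriction of $E$ to $\mathcal V$ contains Lebesgue measure with multiplicity space $L^2(O)$.

Countably many such balls cover the open chamber. By Step 4, the principal part is therefore equivalent to Lebesgue measure on the chamber with countably infinite multiplicity. By the Plancherel theorem for $X$, so is $L^2(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

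\bibitem{BS87} E. P. van den Ban and H. Schlichtkrull, \emph{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces}, J. Reine Angew. Math. 380 (1987), 108--165.

\bibitem{BS89} E. P. van den Ban and H. Schlichtkrull, \emph{Local boundary data of eigenfunctions on a Riemannian symmetric space}, Invent. Math. 98 (1989), 639--657.

\bibitem{Ber} J. Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. 5 (1988), 663--710.

\bibitem{Bor} D. Borthwick, \emph{Scattering theory for conformally compact metrics with variable curvature at infinity}, J. Funct. Anal. 184 (2001), 313--376.

\bibitem{CV} F. Cardoso and G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds. II}, Ann. Henri Poincar\'e 3 (2002), 673--691.

\bibitem{EO} S. Edwards and H. Oh, \emph{Temperedness of $L^2(\Gamma\backslash G)$ and positive eigenfunctions in higher rank}, Commun. Amer. Math. Soc. 3 (2023), 744--778.

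\bibitem{GM} C. Guillarmou and R. Mazzeo, \emph{Resolvent of the Laplacian on geometrically finite hyperbolic manifolds}, Invent. Math. 187 (2012), 99--144.

\bibitem{HV} N. Haber and A. Vasy, \emph{Propagation of singularities around a Lagrangian submanifold of radial points}, Bull. Soc. Math. France 143 (2015), 679--726.

\bibitem{Hel} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984; \emph{Geometric Analysis on Symmetric Spaces}, Amer. Math. Soc., 1994.

\bibitem{IS} K. Ito and E. Skibsted, \emph{Radiation condition bounds on manifolds with ends}, J. Funct. Anal. 278 (2020), 108449.

\bibitem{Kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.

\bibitem{KL} A. Kiselev and Y. Last, \emph{Solutions, spectrum, and dynamics for Schr\"odinger operators on infinite domains}, Duke Math. J. 102 (2000), 125--150.

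\bibitem{Kum} H. Kumura, \emph{Limiting absorption principle on manifolds having ends with various measure growth rate limits}, Proc. Lond. Math. Soc. 107 (2013), 517--548.

\bibitem{LP} P. Lax and R. Phillips, \emph{Translation representations for automorphic solutions of the wave equation in non-Euclidean spaces, I--III}, Comm. Pure Appl. Math. 37 (1984) and 38 (1985).

\bibitem{LWW} C. Lutsko, T. Weich and L. Wolf, \emph{Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces}, arXiv:2402.02530.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem{Maz88} R. Mazzeo, \emph{The Hodge cohomology of a conformally compact metric}, J. Differential Geom. 28 (1988), 309--339.

\bibitem{Maz91} R. Mazzeo, \emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds}, Amer. J. Math. 113 (1991), 25--45.

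\bibitem{MM} R. Mazzeo and R. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. 75 (1987), 260--310.

\bibitem{Mel} R. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering Theory (Sanda, 1992), Dekker, 1994, 85--130.

\bibitem{Pat} S. J. Patterson, \emph{The Laplacian operator on a Riemann surface}, Compositio Math. 31 (1975), 83--107.

\bibitem{SW} A. S\'a Barreto and Y. Wang, \emph{The semiclassical resolvent on conformally compact manifolds with variable curvature at infinity}, Comm. Partial Differential Equations 41 (2016), 1230--1302.

\bibitem{Vasy} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013), 381--513.

\bibitem{WW} T. Weich and L. Wolf, \emph{Absence of principal eigenvalues for higher rank locally symmetric spaces}, Comm. Math. Phys. 403 (2023), 1275--1295.

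\end{thebibliography}

\end{document}
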